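\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ini}{in}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pr}{\mathrm{prin}}

\title{Finite generation of upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an upper cluster algebra of full rank is finitely generated iff every
integral vector is the $g$-vector of a pointed element. In particular, finite
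generation does not depend on the coefficients, and it forces canonical Gorenstein
singularities. The proof uses the symplectic form of the cluster variety to exclude
log canonical centres.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper cluster algebras and $g$-vectors}

Let $\tilde B=(b_{ji})$ be an $m\times n$ integer matrix \emph{of rank $n$} whose
top $n\times n$ block $B$ is skew-symmetrizable. In the field
$K=\C(x_1,\dots,x_m)$ put
$$
z_i=\prod_{j=1}^m x_j^{b_{ji}},\qquad x_i'=\frac{1+z_i}{x_i}\qquad (1\le i\le n).
$$
Let $T$ be the torus with coordinates $x_1,\dots,x_m$, and let $T_i$ be the torus
obtained by using $x_i'$ in place of $x_i$. The \emph{upper cluster algebra} is
$$
U(\tilde B):=\OO(T)\cap\OO(T_1)\cap\dots\cap\OO(T_n).
$$
Since the rank is full, this agrees with the intersection over all seeds
\cite[Corollary 1.9]{BFZ}. The variables $x_{n+1},\dots,x_m$ are called frozen.
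For a set $I$ of frozen indices, $U^I(\tilde B)$ denotes the subring of elements
which are polynomial in the $x_j$, $j\in I$.

If $m=2n$ and the bottom block is the identity, one speaks of \emph{principal
coefficients}. In this case we write $U_{\pr}$ for the algebra, $y_i$ for
$x_{n+i}$, and $\hat y_i=y_i\prod_{j\le n}x_j^{b_{ji}}$ for $z_i$. An element of
$U_{\pr}$ is \emph{pointed} if it has the form
$$
x^gF(\hat y_1,\dots,\hat y_n)
$$
where $g\in\Z^n$ and $F$ is a polynomial with $F(0)=1$ (cf. \cite{FZ,Qin}). We then
call $g$ a \emph{$g$-vector} of $B$. We stress that all pointed elements are
allowed here, not only cluster monomials.

Berenstein, Fomin and Zelevinsky \cite[\S1]{BFZ} asked when an upper cluster algebra
is finitely generated. They proved finite generation in the acyclic case. Muller
\cite{Muller} extended this to locally acyclic algebras, and these have canonical
singularities by \cite{BMRS}. Gross, Hacking, Keel and Kontsevich \cite{GHKK}
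obtained finite generation results assuming that there are enough global monomials,
e.g. when there is a reddening sequence. See also \cite{EFMS}, where log Fano
compactifications are constructed assuming finite generation and mild singularities.
In the other direction, Speyer \cite{Speyer} and Gross, Hacking and Keel \cite{GHK}
found examples with $n=3$ which are not finitely generated. To our knowledge, no
criterion which is both necessary and sufficient has been available.\\

\textbf{Results.}
In sections 2 to 4, we give such a criterion for all algebras of full rank:

\begin{thm}\label{t-main}
Let $\tilde B$ be as above and let $I$ be any set of frozen indices. Then the
following are equivalent:

$(1)$ $U^I(\tilde B)$ is a finitely generated $\C$-algebra;

$(2)$ the exponents of the monomials occurring in elements of $U(\tilde B)$ do not
lie in a closed linear half-space of $\R^m$;

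$(3)$ every element of $\Z^n$ is a $g$-vector of $B$;

$(4)$ $B$ has a $g$-vector all of whose entries are negative.
\end{thm}

So finite generation depends only on the mutation class of $B$, and it is detected
by a single element. The implication $(2)\Rightarrow(1)$ is a fairly standard
application of \cite{BCHM}. The main content is $(1)\Rightarrow(3)$. The proof also
gives:

\begin{thm}\label{t-sing}
If $U^I(\tilde B)$ is finitely generated, then it is Gorenstein with canonical
singularities. In particular, it is Cohen--Macaulay with rational singularities.
\end{thm}

In section 5, we apply the criterion to the oriented triangles. The case
$a=b=c\ge3$ below is the example of \cite{Speyer,GHK}.

\begin{thm}\label{t-triangle}
Assume that $B$ is given by an oriented triangle with $a,b,c\ge1$ arrows on its
sides. Then $U^I(\tilde B)$ is finitely generated iff
$$
a^2+b^2+c^2>abc.
$$
For arbitrary $B$, if some matrix in its mutation class has a principal submatrix
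given by an oriented triangle with $a^2+b^2+c^2\le abc$, then $U^I(\tilde B)$ is
not finitely generated.
\end{thm}

The rank assumption cannot be dropped. For $a=b=c=3$ without frozen variables, the
upper cluster algebra is the ring of the hypersurface
$tx_1x_2x_3=x_1^3+x_2^3+x_3^3$ \cite{MM}, which is not canonical. Note also that
condition (3) holds if all theta functions of \cite{GHKK} with principal
coefficients are Laurent polynomials, as predicted by the Fock--Goncharov conjecture
\cite{FG}. We do not prove the converse of this.\\

\textbf{Conventions.}
We work over $\C$, and differential forms are over $\C$ unless indicated otherwise.
For singularities of pairs we follow \cite{Kollar}. An \emph{lc place} is a prime
divisor over the variety with log discrepancy zero. We write $\dlog f=df/f$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties of upper cluster algebras}

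\begin{defn}
Each $w\in\R^m$ defines a \emph{monomial valuation} of $K$: for a Laurent polynomial
$f$, the number $w(f)$ is the minimum of $\langle w,a\rangle$ over the monomials
$x^a$ occurring in $f$. For a subalgebra $R\subseteq\OO(T)$ put
$$
\Sigma(R)=\{w\in\R^m\mid w(f)\ge0\text{ for all }f\in R\}.
$$
This is a closed convex cone. It is rational polyhedral if $R$ is finitely generated.
Condition (2) of Theorem \ref{t-main} says that $\Sigma(U(\tilde B))=0$.
\end{defn}

\begin{rem}[Homogeneous elements]\label{r-homog}
Write $f\in\OO(T)$ as $\sum_d f_dx_i^d$ with $f_d$ free of $x_i$. Then
$f\in\OO(T_i)$ iff $(1+z_i)^d$ divides $f_{-d}$ for all $d>0$. So $U(\tilde B)$ is
graded by $\Z^m/\tilde B\Z^n$. Its homogeneous elements have the form
$x^{\tilde g}F(z_1,\dots,z_n)$ with $F\in\C[Z_1^{\pm1},\dots,Z_n^{\pm1}]$.

Let $g$ consist of the first $n$ entries of $\tilde g$. The $z_i$ are algebraically
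independent. Hence $x^{\tilde g}F(z)$ lies in $U(\tilde B)$ iff, for all $i\le n$ and
$d>0$, the sum of the terms $c_\alpha Z^\alpha$ of $F$ with $g_i+(B\alpha)_i=-d$ is
divisible by $(1+Z_i)^d$. We denote the space of such $F$ by $V_g$. It depends only
on $B$ and $g$.

In particular, $g$ is a $g$-vector iff $V_g$ contains a polynomial with constant term
$1$. The $g$-vectors form a monoid containing the standard basis of $\Z^n$.
\end{rem}

\begin{lem}\label{l-coeff}
$(1)$ $\Sigma(U(\tilde B))=0$ iff $\Sigma(U_{\pr})=0$.

$(2)$ If $U^I(\tilde B)$ is finitely generated, then so is $U_{\pr}$.
\end{lem}
\begin{proof}
(1) The frozen variables are units, so $\Sigma(U(\tilde B))\subseteq\R^n\times0$.
There it is defined by the inequalities $\langle w,g+B\alpha\rangle\ge0$, where
$Z^\alpha$ occurs in an element of $V_g$. These depend only on $B$.

(2) The ring $U(\tilde B)$ is obtained from $U^I(\tilde B)$ by inverting
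$\prod_{j\in I}x_j$. So it has finitely many homogeneous generators
$x^{\tilde g_a}F_a(z)$. Let $S\subseteq U_{\pr}$ be generated by the $y_i^{\pm1}$ and
the $x^{g_a}F_a(\hat y)$.

Take $F\in V_g$. Then $x^{(g,0)}F(z)$ is a linear combination
$\sum c_lx^{\tilde h_l}H_l(z)$ of products of generators having the same degree. Thus
$\tilde h_l=(g,0)+\tilde B\alpha_l$ for some $\alpha_l\in\Z^n$, and
$F=\sum c_lZ^{\alpha_l}H_l$. Therefore
$$
x^gF(\hat y)=\sum c_l\,y^{\alpha_l}x^{h_l}H_l(\hat y)\in S,
$$
and $S=U_{\pr}$.
\end{proof}

\begin{rem}[The volume form]\label{r-volume}
The form $\Omega=\dlog x_1\wedge\dots\wedge\dlog x_m$ has no zeros or poles on $T$
and on the $T_i$. Along any prime divisor over $T$ or over a compactification of $T$
it has at most a simple pole. It has a pole exactly when the valuation of the divisor
is monomial \cite[\S1]{GHK}.

Assume that $R=U^I(\tilde B)$ is finitely generated, and put $W=\Spec R$. The ring
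$R$ is a Krull domain with fraction field $K$. It is defined by the valuations of the
prime divisors of $T,T_1,\dots,T_n$ together with the $\ord_{x_j}$, $j\in I$. So $W$
is normal, and each prime divisor of $W$ gives one of these valuations.

For $j\in I$, the element $x_j$ is not a unit of $R$, hence $D_j=\Div x_j$ is a prime
divisor. Put $D=\sum_{j\in I}D_j$. Then $\Div\Omega=-D$, so $K_W+D\sim0$. Moreover,
$(W,D)$ is lc, and its lc places correspond to the primitive integral vectors in
$\Sigma(R)$.
\end{rem}

\begin{thm}\label{t-sufficient}
Assume that $\Sigma(U(\tilde B))=0$. Then, for every $I$, the algebra
$U^I(\tilde B)$ is finitely generated, and it is Gorenstein with canonical
singularities.
\end{thm}
\begin{proof}
By compactness of the unit sphere, there is a finite-dimensional subspace
$V\subset U(\tilde B)$, containing $1,x_1,\dots,x_m$, such that each $w\ne0$ is
negative on some element of $V$. Choose a smooth projective compactification $X$ of
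$T$ with simple normal crossing boundary such that $V$ defines a morphism on $X$.
We can assume that the valuations $\ord_{x_j}$, $j\in I$, and those of the
components of $\{1+z_i=0\}\subset T_i$ all appear as boundary components. Let $C$ be
the sum of the other boundary components. Then $U^I(\tilde B)=\OO(X\setminus C)$.

For a boundary component $P$ put $m_P=-\min_{f\in V}\ord_Pf\ge0$. The divisor
$M=\sum m_PP$ is free and big. If $P$ is monomial, then $m_P\ge1$. If $P$ comes from
some $T_i$, then $m_P=\ord_P\Omega=0$.

Take a small rational number $\lambda>0$ and a general $H\in|M|$. Let $P_j$ be the
divisor of $\ord_{x_j}$, and put
$$
\Delta_0=\Bigl(1-\frac\lambda2\Bigr)C+\sum_{j\in I}(1-\lambda m_{P_j})P_j,
\qquad \Delta=\Delta_0+\lambda H.
$$
Then $(X,\Delta)$ is klt and
$$
K_X+\Delta\sim_\Q N:=\Div\Omega+\Delta_0+\lambda M.
$$
Comparing coefficients gives $N\ge0$ and $\Supp N=C$. The log canonical ring of a
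projective klt pair with rational boundary is finitely generated
\cite[Corollary 1.1.2]{BCHM}. So $\bigoplus_{l\ge0}H^0(X,lrN)$ is finitely generated
for sufficiently divisible $r$. Inverting $1\in H^0(X,rN)$ and taking the part of
degree zero gives $\OO(X\setminus C)$, which is therefore finitely generated.

Now use the notation of Remark \ref{r-volume}. Both $K_W$ and $D$ are Cartier. The
log discrepancy of a divisor $E$ with respect to $W$ is the sum of two non-negative
integers: its log discrepancy with respect to $(W,D)$, and $\ord_ED$. If both
vanished, then $\ord_E$ would be a non-zero element of $\Sigma(U(\tilde B))$. Thus
$W$ is canonical. Hence it has rational singularities and is Gorenstein.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Symplectic forms and graded rings}

\textbf{Set up.}
In this section and the next one the coefficients are principal, so $K=\C(x,y)$ and
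$m=2n$. We index the frozen variables by $1,\dots,n$. Choose positive integers $d_i$
with $d_ib_{ji}=-d_jb_{ij}$. We use the cluster symplectic form (cf. \cite{GSV,FG})
$$
\sigma=\sum_i d_i\dlog y_i\wedge\dlog x_i
+\frac12\sum_{i,j}d_ib_{ji}\dlog x_j\wedge\dlog x_i .
$$
The terms involving $x_i$ add up to
$$
d_i\dlog\hat y_i\wedge\dlog x_i=-d_i\dlog\hat y_i\wedge\dlog x_i',
$$
and $\sigma^n$ is a non-zero multiple of $\Omega$. So $\sigma$ is regular and
non-degenerate on $T$ and on each $T_i$.

For $v\in\Z^{2n}$, let $\partial_v$ be the derivation of $K$ which multiplies each
monomial $\mu$ by $v(\mu)$. We say that $f\in K$ is \emph{$v$-homogeneous of degree
$j$} if $\partial_vf=jf$. Put $\sigma(v,w)=\sigma(\partial_v,\partial_w)$. This is an
integral skew form, which we extend to $\R^{2n}$. There is a unique monomial $\chi_v$
with
$$
\iota_{\partial_v}\sigma=\dlog\chi_v,\qquad\text{that is,}\qquad
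w(\chi_v)=\sigma(v,w)\ \text{ for all }w.
$$
We normalise the Poisson bracket of $\sigma$ by $\{\chi_v,f\}=\chi_v\partial_vf$. The
bracket of two monomials is a multiple of their product, hence
\begin{equation}\label{e-bracket}
w(\{f,g\})\ge w(f)+w(g)
\end{equation}
for all $f,g\in K$ and $w\in\R^{2n}$. Let $e_i\in\Z^{2n}$ correspond to $\ord_{y_i}$.
Then
\begin{equation}\label{e-ei}
\chi_{e_i}=x_i^{d_i},\qquad \sigma(e_i,w)=d_iw(x_i),\qquad
d_i\{x_i,f\}=x_iy_i\frac{\partial f}{\partial y_i}.
\end{equation}

The next lemma is the source of the obstruction to finite generation. It is an
algebraic form of the Duistermaat--Heckman formula \cite{DH}. Kaledin \cite{Kaledin}
uses the same principle in his study of symplectic singularities.

\begin{lem}\label{l-curve}
Let $v\in\Z^{2n}$ be non-zero. Let $G=\bigoplus_{j\ge0}G_j\subset K$ be a normal
subring with fraction field $K$, where $G_j$ consists of $v$-homogeneous elements of
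degree $j$. Assume that $F=G_0$ is a field containing $\C$ and $\chi_v$, and that $G$
is a finitely generated $F$-algebra. Then $\sigma$ has a pole along some prime divisor
of $\Spec G$.
\end{lem}
\begin{proof}
Suppose not. Then $\sigma$ is regular on the regular locus of $\Spec G$. Since
$\chi_v$ is non-constant, $\dlog\chi_v$ is a non-zero element of $\Omega_{F/\C}$.
Also $G\ne F$, because $v\ne0$.

If $\dim G=1$, then $\Spec G$ is regular. The vector field $\partial_v$ vanishes at
the vertex but $\iota_{\partial_v}\sigma=\dlog\chi_v$ does not. This is a
contradiction.

So assume that $\dim G\ge2$. The singular locus of $\Spec G$ is a cone of codimension
at least two. Cutting by general hypersurfaces, we find an integral projective curve
in $\Proj G$ which misses the image of this locus. After a finite cover, this gives
a smooth projective curve $\Gamma$ over $F$ and a graded homomorphism
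$$
G\to F(\Gamma)[t],\qquad g\mapsto\gamma(g)t^{\deg g}.
$$
Let $g_a$ be homogeneous generators of $G$ of positive degree, and put
$$
L=-\sum_{p\in\Gamma}\min_a\frac{\ord_p\gamma(g_a)}{\deg g_a}\;p.
$$
After a further cover, $L$ is integral. The $\gamma(g_a)$ are sections of
$(\deg g_a)L$ without common zeros, and $\deg L>0$ since $\Gamma\to\Proj G$ is not
constant. Let $P\to\Gamma$ be the $\mathbb G_m$-torsor
$\Spec_\Gamma\bigoplus_{j\in\Z}\OO_\Gamma(jL)$. We get an equivariant $F$-morphism
from $P$ to the regular locus of $\Spec G$.

Let $\tau$ be the pullback of $\sigma$ to $P$, and let $\theta$ be the Euler vector
field of $P$. Then $\tau$ is regular and invariant, and
$\iota_\theta\tau=\dlog\chi_v$. Consider the exact sequence
$$
0\to\Omega_{F/\C}\otimes_F\OO_P\to\Omega_{P/\C}\to\Omega_{P/F}\to0.
$$
The image of $\tau$ in $\Omega^2_{P/F}$ is killed by $\iota_\theta$. As $P$ is a
surface over $F$ and $\theta$ has no zeros, this image vanishes. So $\tau$ defines an
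invariant section $\sum\beta_l\otimes\alpha_l$ of
$\Omega_{F/\C}\otimes_F\Omega_{P/F}$, and
$$
\sum\alpha_l(\theta)\beta_l=-\dlog\chi_v.
$$
Choose an $F$-linear map $\ell\colon\Omega_{F/\C}\to F$ with
$\ell(\dlog\chi_v)=-1$. Then $\alpha=\sum\ell(\beta_l)\alpha_l$ is an invariant
section of $\Omega_{P/F}$ with $\alpha(\theta)=1$. This is an algebraic connection on
$\OO_\Gamma(L)$, so $\deg L=0$, a contradiction.
\end{proof}

We also need von Neumann's theorem on symmetric games. We include the short proof.

\begin{lem}\label{l-game}
Let $S$ be a skew-symmetric rational $r\times r$ matrix, $r>0$. Then there is a
non-zero $\lambda\in\Q_{\ge0}^r$ such that all entries of $\lambda^tS$ are $\le0$.
\end{lem}
\begin{proof}
The solutions in the standard simplex form a rational polytope, so it is enough to
find a real one. If there is none, the image of the simplex under
$\lambda\mapsto\lambda^tS$ is disjoint from the non-positive orthant. Separating the
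two sets gives $\mu$ in the simplex with $\lambda^tS\mu>0$ for every $\lambda$ in the
simplex. This fails for $\lambda=\mu$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Log canonical places and finite generation}

\textbf{Set up.}
Fix $I\subseteq\{1,\dots,n\}$ and assume that $R=U^I_{\pr}$ is finitely generated.
Let $W=\Spec R$ and $D=\sum_{i\in I}D_i$ be as in Remark \ref{r-volume}. Then
$\sigma$ is regular and non-degenerate at the generic point of every prime divisor
of $W$ other than the $D_i$.

Put $\Sigma=\Sigma(R)$. Since $x_i,y_i\in R$, this rational polyhedral cone lies in
the non-negative orthant. The cone
$$
\Sigma_0=\sum_{i\in I}\R_{\ge0}e_i
$$
is the face of $\Sigma$ defined by $w(x_1)=\dots=w(x_n)=0$.

The bracket preserves $\OO(T)$ and each $\OO(T_i)$, hence it preserves $R$ by
\eqref{e-bracket}. The $y_i$ are units of $U_{\pr}$. So \eqref{e-bracket} and
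\eqref{e-ei} also give
\begin{equation}\label{e-ideal}
\{y_i,R\}\subseteq y_iR,\qquad \{x_i,R\}\subseteq y_iR .
\end{equation}

\begin{thm}\label{t-key}
Let $v\in\Sigma$ be a primitive integral vector such that $\sigma(v,w)\le0$ for every
$w\in\Sigma$. Then $v\in\Sigma_0$.
\end{thm}
\begin{proof}
Let $\mathfrak p\subset R$ be the centre of $v$ and let $\kappa$ be its residue field.
Put $\chi=\chi_v$. Since $v(\chi)=0$, it has a non-zero image $\bar\chi$ in the
residue field of $v$.

\medskip
\emph{Step 1. The element $\bar\chi$ is algebraic over $\kappa$.}

Take a log resolution of $(W,D)$ on which $v$ appears as a divisor. Take as boundary
the birational transform of $D$ plus the reduced exceptional divisor, and run the
minimal model program over $W$ with scaling. It terminates and contracts exactly the
exceptional divisors of positive log discrepancy \cite[Theorem 3.4]{Birkar}. We get a
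projective birational morphism $Y\to W$ and a dlt pair $(Y,D_Y)$ such that
$\Div\Omega=-D_Y$, every exceptional divisor is a component of $D_Y$, and $v=\ord_E$
for a component $E$ of $D_Y$.

The variety $E$ is normal. The form $\sigma$ has logarithmic poles along $D_Y$ and no
other polar divisors. Its residue along $E$ is $\dlog\bar\chi$. Let $Q$ be a prime
divisor on $E$. We claim that $\ord_Q\bar\chi\le0$.

Assume first that $Q$ lies in no other component of $D_Y$. Then $(Y,D_Y)$ is plt at
the generic point of $Q$. The coefficient of $Q$ in the different is $1-1/r$, where
$r=1$ iff $Y$ is smooth at this point. Since $K_Y+D_Y$ is Cartier, $r=1$. So $\sigma$
is a section of $\Omega^2_Y(\log E)$ near this point, and its residue is regular
there. Thus $\ord_Q\bar\chi=0$.

Now assume that $Q$ lies in another component $E'$. Then $(Y,E+E')$ is simple normal
crossing at the generic point of $Q$. For rational $\epsilon>0$, let $w_\epsilon$ be
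the valuation with weights $(1,\epsilon)$ along $(E,E')$. It is proportional to an lc
place of $(W,D)$, so it belongs to $\Sigma$. For small $\epsilon$ we get
$$
\epsilon\ord_Q\bar\chi=w_\epsilon(\chi)=\sigma(v,w_\epsilon)\le0 .
$$

This proves the claim. Hence $\bar\chi^{-1}$ is a regular function on $E$. As $E$ is
proper over $\Spec R/\mathfrak p$, this function is integral over $R/\mathfrak p$.

\medskip
\emph{Step 2. Construction of an Euler derivation.}

Let $\Phi\in R_{\mathfrak p}[t]$ be a monic lift of the minimal polynomial of
$\bar\chi$. Put $A=R_{\mathfrak p}[t]/(\Phi)$ and let $h\in A$ be the class of $t$.
The ring $A$ is local and finite \'etale over $R_{\mathfrak p}$. So it is a normal
domain, and derivations and the bracket of $R_{\mathfrak p}$ extend uniquely to it.

Let $\hat K$ be the completion of $K$ with respect to $v$. By Hensel's lemma we can
embed $A$ in the valuation ring of $\hat K$ so that $h$ has residue $\bar\chi$. Then
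$h$ is a unit of $A$, and $h=\chi u$ with $v(u-1)>0$. The bracket, $\partial_v$ and
the $\partial/\partial y_i$ extend to $\hat K$ by continuity, and \eqref{e-bracket}
holds on $\hat K$ for $w=v$. By uniqueness, this bracket agrees with the one on $A$.

Consider the derivation
$$
\delta=h^{-1}\{h,\cdot\}=\partial_v+u^{-1}\{u-1,\cdot\}
$$
of $A$. By the Jacobi identity it is also a derivation of the bracket. Put
$\mathfrak a_j=\{f\in A\mid v(f)\ge j\}$. By \eqref{e-bracket},
\begin{equation}\label{e-euler}
(\delta-j)\mathfrak a_j\subseteq\mathfrak a_{j+1}.
\end{equation}

\medskip
\emph{Step 3. Passing to a graded ring.}

This is the classical passage from an Euler derivation to a grading
(cf. \cite{Saito}). The valuation $v$ is divisorial on the fraction field of $A$ and
is centred at the maximal ideal of $A$. By Izumi's theorem \cite{Rees}, the ideals
$\mathfrak a_j$ define the same topology as the powers of the maximal ideal. So the
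completion of $A$ is $\hat A=\varprojlim A/\mathfrak a_j$.

By \eqref{e-euler}, the operator $\prod_{l<j}(\delta-l)$ kills $A/\mathfrak a_j$.
Therefore
$$
\hat A=\prod_{j\ge0}G_j,\qquad
G_j:=\ker(\delta-j)\simeq\mathfrak a_j/\mathfrak a_{j+1}.
$$
Every $\delta$-stable ideal of $\hat A$, being closed, contains the components of
each of its elements. The ring $G=\bigoplus G_j$ is a graded Poisson subalgebra of
$\hat A$, and $G_0$ is a field. Homogeneous elements giving a basis of the cotangent
space of $\hat A$ generate $G$ over $G_0$, by induction on the degree. Thus $G$ is
finitely generated over $G_0$, and $\hat A$ is its completion at the irrelevant ideal
$G_+$. Since $\hat A$ is normal, so is $G$.

Each non-zero $f\in\hat K$ has an initial form $\ini f\in K$, namely the
$v$-homogeneous element with $v(f-\ini f)>v(f)$. Taking initial forms identifies
$G\simeq\bigoplus\mathfrak a_j/\mathfrak a_{j+1}$ with the subring of $K$ spanned by
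the $\ini f$, $f\in A$. This respects brackets, because the bracket of $K$ is
$v$-homogeneous of degree zero. The subring contains $x_i$, $y_i$ and $\chi=\ini h$.
In particular, its fraction field is $K$, and $\chi\in G_0$.

\medskip
\emph{Step 4. The form $\sigma$ is regular at every height one prime $\mathfrak q$
of $G$ containing none of the $y_i$.}

For a Poisson algebra $S$, let $\mathfrak d(S)$ be the ideal generated by all
determinants $\det(\{f_a,g_b\})_{1\le a,b\le2n}$ with $f_a,g_b\in S$. If
$\mathfrak d(G)\not\subseteq\mathfrak q$, then the bracket is non-degenerate at
$\mathfrak q$, so its inverse $\sigma$ is regular there.

Suppose that $\mathfrak d(G)\subseteq\mathfrak q$. The ideal $\mathfrak d(G)$ is
non-zero and homogeneous, so $\mathfrak q\subseteq G_+$. By faithful flatness there is
a height one prime $\hat{\mathfrak q}$ of $\hat A$ over $\mathfrak q$. As $G$ is dense
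in $\hat A$ and the bracket is continuous,
$$
\mathfrak d(R)\subseteq\mathfrak d(\hat A)=\mathfrak d(G)\hat A\subseteq
\hat{\mathfrak q}.
$$
By flatness, $\hat{\mathfrak q}\cap R$ has height at most one. It contains
$\mathfrak d(R)$, so it is the ideal of some $D_i$. The ideal $y_i\hat A$ is
$\delta$-stable by \eqref{e-ideal}. So $\hat{\mathfrak q}$ contains the lowest
component of $y_i\in\hat A$, which is the element $y_i$ of $G\subset K$. This
contradicts the choice of $\mathfrak q$.

\medskip
\emph{Step 5. Splitting off the frozen variables.}

Let $J=\{i\mid v(y_i)>0\}\subseteq I$, and take $i\in J$. By \eqref{e-ideal},
$\delta x_i\in y_i\hat A$. So all components of $x_i\in\hat A$ of positive degree lie
in $y_i\hat A$. On the other hand, $x_i\notin y_i\hat A$: otherwise
$x_i/y_i\in R_{\mathfrak p}$, although this function has a pole along $D_i$, which
passes through $\mathfrak p$. Thus the component of degree zero is non-zero. In other
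words, $v(x_i)=0$, and $x_i$ is a unit of $A$.

By \eqref{e-ei} and \eqref{e-ideal}, $\partial/\partial y_i$ now preserves $A$. It is
$v$-homogeneous of negative degree, so it preserves $G\subset K$ and is locally
nilpotent on $G$. These derivations commute, and $\partial y_l/\partial y_i$ is $1$
for $l=i$ and $0$ otherwise. Therefore
$$
G=G'[y_i\mid i\in J],
$$
where $G'$ is their common kernel. The ring $G'$ is graded and $G'_0=G_0$.

Put
$$
v'=v-\sum_{i\in J}v(y_i)e_i,\qquad F=G_0(y_i\mid i\in J),\qquad
G''=G'\otimes_{G_0}F.
$$
Then $G''$ is a localisation of $G$ in which all the $y_i$ are units. So it is
normal, and by Step 4 the form $\sigma$ has no polar divisor on $\Spec G''$. On $G'$
we have $\partial_{v'}=\partial_v$. Hence $G''$ is non-negatively graded by $v'$ and
is finitely generated over $G''_0=F$. Finally,
$$
\chi_{v'}=\chi\prod_{i\in J}x_i^{-d_iv(y_i)}\in F.
$$
If $v'\ne0$, this contradicts Lemma \ref{l-curve}. So $v'=0$, that is,
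$v\in\Sigma_0$.
\end{proof}

\begin{thm}\label{t-cone}
If $U^I_{\pr}$ is finitely generated, then $\Sigma=\Sigma_0$.
\end{thm}
\begin{proof}
Let $I_0$ be the set of $i\in I$ such that $w(x_i)=0$ for every $w\in\Sigma$. Let
$v_1,\dots,v_r$ be the primitive generators of the extremal rays of $\Sigma$ other
than the $e_i$, $i\in I_0$. It is enough to show that $r=0$.

Assume that $r>0$. By Lemma \ref{l-game} there are rational $\lambda_a\ge0$, not all
zero, such that $v=\sum\lambda_av_a$ satisfies $\sigma(v,v_b)\le0$ for all $b$. Since
$\Sigma$ contains no line, $v\ne0$, and we can scale it to be primitive. For
$i\in I_0$ we have $\sigma(v,e_i)=0$ by \eqref{e-ei}. So $\sigma(v,w)\le0$ for every
$w\in\Sigma$.

By Theorem \ref{t-key}, $v\in\Sigma_0$. As $\Sigma_0$ is a face, each $v_a$ with
$\lambda_a>0$ is one of the $e_i$ with $i\in I\setminus I_0$. Thus
$v=\sum_{i\in I\setminus I_0}c_ie_i$ with $c_i\ge0$ not all zero. For $w\in\Sigma$ we
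get
$$
\sum c_id_iw(x_i)=\sigma(v,w)\le0.
$$
All the terms are non-negative. So $c_i>0$ implies $i\in I_0$, a contradiction.
\end{proof}

We now return to arbitrary coefficients of full rank.

\begin{proof}[Proof of Theorems \ref{t-main} and \ref{t-sing}]
$(1)\Rightarrow(2)$: By Lemma \ref{l-coeff} (2), $U_{\pr}$ is finitely generated.
Theorem \ref{t-cone}, for the empty set of frozen indices, gives $\Sigma(U_{\pr})=0$.
Now apply Lemma \ref{l-coeff} (1).

$(2)\Rightarrow(1)$: This is Theorem \ref{t-sufficient}. Together with the previous
implication, it also proves Theorem \ref{t-sing}.

$(2)\Rightarrow(3)$: Let $R\subset U_{\pr}$ consist of the elements which are
polynomial in all the $y_i$. By Lemma \ref{l-coeff} (1) and Theorem
\ref{t-sufficient}, $R$ is finitely generated. Fix a finite set of generators. Let
$0\ne u\in\R^n$, and let $\epsilon>0$ be sufficiently small. By Theorem \ref{t-cone},
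$(\epsilon u,1,\dots,1)\notin\Sigma(R)$. So some generator contains a monomial
$x^gy^c$ with
$$
\epsilon\langle u,g\rangle+c_1+\dots+c_n<0.
$$
Since $c\ge0$ and $\epsilon$ is small, $c=0$ and $\langle u,g\rangle<0$. The
homogeneous component of this generator which contains $x^g$ is a scalar multiple of
a pointed element, by Remark \ref{r-homog}.

So the monoid of $g$-vectors lies in no closed linear half-space. Hence it spans
$\R^n$ as a convex cone, and therefore it is a group. It contains the standard basis,
so it is $\Z^n$.

$(3)\Rightarrow(4)$: This is clear.

$(4)\Rightarrow(2)$: Let $w\in\Sigma(U_{\pr})$. Then $w(y_i)=0$ and $w(x_i)\ge0$ for
all $i$. Moreover, $\sum g_iw(x_i)\ge0$ for each $g$-vector $g$. Taking $g$ with
negative entries gives $w=0$. Now apply Lemma \ref{l-coeff} (1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Submatrices and oriented triangles}

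\begin{lem}\label{l-sub}
If $B$ satisfies the conditions of Theorem \ref{t-main}, then so does each principal
submatrix of each matrix in its mutation class.
\end{lem}
\begin{proof}
Mutation changes neither $U(\tilde B)$ nor the rank of $\tilde B$ \cite{BFZ}. So it
is enough to treat the submatrix $B_S$ of $B$ given by a subset
$S\subseteq\{1,\dots,n\}$. Let $F\in V_g$ be a polynomial with constant term $1$.
Setting $Z_j=0$ for $j\notin S$ preserves the divisibility conditions of Remark
\ref{r-homog} for $i\in S$. So $(g_i)_{i\in S}$ is a $g$-vector of $B_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-triangle}]
By Lemma \ref{l-sub}, it is enough to prove the first statement. By Theorem
\ref{t-main} we can assume that the coefficients are principal, and we need to decide
when $\Sigma(U_{\pr})=0$. Write
$$
B=\begin{pmatrix}0&a_3&-a_2\\-a_3&0&a_1\\a_2&-a_1&0\end{pmatrix},\qquad
p=a_1a_2a_3,\qquad q=a_1^2+a_2^2+a_3^2.
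$$
Give $x_i$ weight $a_i$ and $y_i$ weight zero. Then $\hat y_i$ has weight zero, so
$U_{\pr}$ is graded by weight. The numerator $P_i$ of $1+\hat y_i$ has weight $p/a_i$.
For example, $P_1=x_2^{a_3}+y_1x_3^{a_2}$.

Assume that $q\le p$. Write a non-zero element $f\in U_{\pr}$ of pure weight as
$Q/x_1^{r_1}x_2^{r_2}x_3^{r_3}$, where $r_i\in\Z$ and $Q$ is a polynomial in the
$x_i$ divisible by none of them. Let $e\ge0$ be the weight of $Q$. If $r_i>0$, then
$P_i^{r_i}$ divides $Q|_{x_i=0}$. So in any case $r_i\le ea_i/p$, and the weight of
$f$ is
$$
e-\sum a_ir_i\ge e(1-q/p)\ge0.
$$
Thus $(a_1,a_2,a_3,0,0,0)\in\Sigma(U_{\pr})$, and $U_{\pr}$ is not finitely generated.

Now assume that $q>p$. We work over $\C(y)$. Clearing denominators in $y$ does not
affect the valuations $w\in\R^3\times0$, and these are the only ones we need to
exclude. Let $X$ be the blow-up of the weighted projective stack
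$\mathbb P(a_1,a_2,a_3)$ along the three disjoint smooth substacks $x_i=P_i=0$. Let
$E_i$ be the exceptional divisors and let $H$ be the pullback of $\OO(1)$. Let
$C_i\sim a_iH-E_i$ be the birational transform of $x_i=0$. Sections of $lH$ on
$X\setminus\bigcup C_i$ are elements of $U_{\pr}\otimes_{\C[y]}\C(y)$ of weight $l$.

We have $H^2=1/p$ and $E_i^2=-a_i(p/a_i)H^2=-1$. So $C=\sum a_iC_i$ satisfies
$$
C\cdot C_i=a_i(q/p-1)>0.
$$
Thus, on the coarse surface, $C$ is nef and big, and it is ample on its own support.
By the Zariski--Fujita theorem \cite{Fujita}, a line bundle which is ample on its base
locus is semi-ample. So $C$ is semi-ample.

Let $0\ne w\in\R^3$. If $w$ is not proportional to $(a_1,a_2,a_3)$, then it induces a
valuation with centre in $\Supp C$. A section of a multiple of $C$ which does not
vanish at the centre gives an element $f$ of weight zero with $w(f)<0$. If $w$ is a
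negative multiple of $(a_1,a_2,a_3)$, then $w(x_1)<0$. If it is a positive multiple,
take a non-zero section of $rC-lH$ with $r,l>0$, which exists as $C$ is big. This
gives an element $f$ of weight $-l$, so again $w(f)<0$. Therefore
$\Sigma(U_{\pr})=0$.
\end{proof}

\end{document}
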